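# Amenability and periodic orbits of Anosov flows: a relative criterion and the subexponential term

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dougall and Sharp proved that a transitive regular cover $X$ of an Anosov flow has the same Gurevič entropy as its maximal abelian subcover if and only if the deck group $G$ is amenable. We strengthen this in two ways. First, for every normal subgroup $N$ of $G$, we show that $h(X)=h([N,N]\backslash X)$ if and only if $N$ is amenable. Second, for every $G$, we bound the number of closed orbits from above and below in terms of the return probability of simple random walk on $G$. For virtually nilpotent $G$ this gives the exact order of magnitude.

## 1. Introduction

Let $\phi$ be an Anosov flow on a closed connected manifold $M$, and let $X\to M$ be a regular cover with deck group $G$. **Throughout, we assume that the lifted flow, also written $\phi$, is topologically transitive.** The group $G$ is finitely generated, and $e$ denotes its identity.

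Let $H\le G$ and let $W\subset H\backslash X$ be non-empty, open and relatively compact. The Gurevič entropy is
$$h(H\backslash X)=\limsup_{T\to\infty}\frac1T\log\#\{\text{periodic orbits in }H\backslash X\text{ of period}\le T\text{ meeting }W\}.$$
It does not depend on $W$ (Lemma 1). Put $X^{\rm ab}=[G,G]\backslash X$. Let $\Pi(T)$ be the number of periodic orbits in $M$ of period at most $T$ that lift to closed curves in $X$. As in [DS2], iterates of prime orbits are counted.

### Previous results

Dougall and Sharp [DS2] proved that
$$h(X)=h(X^{\rm ab})\iff G\text{ is amenable}.\tag{1}$$
This extended results for geodesic flows and symmetric extensions [Ro, St, DS1]. Analogues now exist for random walks [DS3] and Gibbs–Markov maps [GT1], and Sharp [Sh2] proved the implication "amenable $\Rightarrow$ equality" over countable Markov shifts.

The converse implication has required a strong recurrence property of the base, such as big images and preimages [St, Sh2] or strong positive recurrence [CDST, Do]. These properties fail when the base is itself an infinite regular cover. For *symmetric random walks*, the comparison of a group with an infinite quotient is due to Kesten [Ke], with extensions in [AGV, Fr].

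Finer counting results are known for special groups. If $G$ is abelian of rank $d$ and $\phi$ is weak mixing, then $\Pi(T)\sim Ce^{h(X)T}T^{-1-d/2}$ [Sh1]. Katsuda [Ka] gives asymptotic expansions for torsion-free nilpotent covers of surfaces of constant curvature $-1$, and leaves variable curvature and general Anosov flows open. A local limit theorem for dihedral extensions of Gibbs–Markov maps is in [GT2].

### New results

A subgroup is *uniformly recurrent* if the closure of its conjugacy class in $\{0,1\}^G$ is a minimal $G$-space. Normal subgroups are examples. Let $R$ be the amenable radical of $G$, that is, its largest amenable normal subgroup.

**Theorem A.**

1. *Let $N\le G$ be normal, or more generally uniformly recurrent. Then*
$$h(X)=h([N,N]\backslash X)\iff N\text{ is amenable}.$$
2. *There is a normal subgroup $K$ of $G$ such that, for normal $N$, one has $h(N\backslash X)=h(X)$ if and only if $N\le K$. Moreover $[R,R]\le K\le R$, and $R/K$ is torsion-free.*
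3. *If $H$ is any subgroup with $h(H\backslash X)=h(X)$, then the closure of its conjugacy class contains an amenable subgroup.*

Statement (1) is the case $N=G$ of part 1. In general, part 1 says that the criterion holds over the possibly non-compact base $N\backslash X$. Its "if" direction uses Roblin's averaging argument, as in [DS2]. The main new points are the strict inequalities and the existence of $K$.

**Corollary.** *Let $\Gamma$ be the fundamental group of a closed negatively curved manifold, and let $1\ne N_1\le N_2$ be normal subgroups of $\Gamma$. Their critical exponents are equal if and only if $N_2/N_1$ is amenable.*

The case $N_2=\Gamma$ is due to [Ro, DS1].

Fix a finite symmetric generating set $S\ni e$ of $G$. Let $\mu$ be the uniform measure on $S$, and put
$$p(t)=\mu^{*2\lfloor t\rfloor}(e).$$

**Theorem B.** *For every $G$ there is $C\geq1$ such that, for all large $T$,*
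$$C^{-1}\,p(T)^{C}\ \le\ T\,e^{-h(X^{\rm ab})T}\,\Pi(T)\ \le\ C\,p(T/C).$$
*If $G$ is virtually nilpotent with growth degree $d$, then*
$$\Pi(T)\asymp e^{h(X^{\rm ab})T}\,T^{-1-d/2}.$$
*For amenable $G$ the same estimates hold for prime orbits.*

The function $p$ is non-increasing and supermultiplicative on the integers. Hence
$$p(t)\ge e^{-Ct},\qquad p(At)\ge p(t)^{\lceil 2A\rceil}\quad(t\ge1,\ A>0).\tag{2}$$
So for infinite $G$, Theorem B gives
$$\log\frac{e^{h(X^{\rm ab})T}}{T\,\Pi(T)}\asymp\log\frac1{p(T)}.$$
By Kesten's theorem, the right side is $o(T)$ exactly when $G$ is amenable. Thus (1) is Theorem B read on the exponential scale. If $G$ is polycyclic of exponential growth, for example, both sides have order $T^{1/3}$ [Wo, §§14–15]. We do not obtain a leading constant in the nilpotent case.

Both proofs start by replacing the flow with a non-symmetric random walk on $G$. Below, $c$ and $C$ denote positive constants that may change from line to line.

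## 2. Coding

We use Bowen's coding [Bo] and its lift to $X$ [DS2, §§6–7]. They provide the following.

- An infinite irreducible two-sided subshift of finite type $(\Sigma,\sigma)$ on an alphabet $\mathcal A$, and a Hölder function $r>0$ on $\Sigma$. Birkhoff sums are written $r^n$.
- A continuous map $\pi:\Sigma\to M$ such that $(x,t)\mapsto\phi^t\pi(x)$, for $0\le t<r(x)$, is surjective and bounded-to-one.
- A continuous lift $\tilde\pi:\Sigma\to X$ of $\pi$, and edge labels $\psi(i,j)\in G$, with $\phi^{r(x)}\tilde\pi(x)=\psi(x_0,x_1)\tilde\pi(\sigma x)$.

The label $\psi(w)$ of a path $w$ is the ordered product of its edge labels. Transitivity on $X$ implies [DS2, Lemma 7.3]:
$$\text{for all }i,j\in\mathcal A\text{ and }g\in G,\text{ some non-empty path from }i\text{ to }j\text{ has label }g.\tag{3}$$

Fix $a\in\mathcal A$. Let $\mathcal W=\mathcal W_a$ be the semigroup of non-empty loops at $a$. It is freely generated by the first-return loops. For $w\in\mathcal W$, let $|w|$ be its number of edges and $m(w)$ its number of first-return factors. Put $\ell(w)=r^{|w|}(w^\infty)$, where $w^\infty$ is the associated periodic point. Then
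$$\ell(w)\asymp|w|,\qquad |\ell(ww')-\ell(w)-\ell(w')|\le C_0.\tag{4}$$
Define
$$Z_H(T)=\#\{w\in\mathcal W:\psi(w)\in H,\ \ell(w)\le T\},\qquad Z=Z_{\{e\}}.$$
A periodic orbit $\gamma$ in $M$ has a period $\ell(\gamma)$ and a monodromy conjugacy class $[\gamma]\subset G$.

**Lemma 1.** *For every choice of $a$:*

(a) *$h(H\backslash X)=\limsup T^{-1}\log Z_H(T)$ for every $H$ and $W$.*

(b) *If $H$ is normal, then $\sum\ell(\gamma)\le CZ_H(T+C)$, where the sum is over prime $\gamma$ with $\ell(\gamma)\le T$ and $[\gamma]\subset H$.*

(c) *$Z(T)\le CT\,\Pi(T)$.*

*Proof. From loops to orbits.* The coding is bounded-to-one. So for a prime orbit $\gamma$, at most $C\ell(\gamma)$ points $x$ satisfy $\pi(x)\in\gamma$. A loop $w$ is determined by $w^\infty$ and $\ell(w)$. If $\pi(w^\infty)\in\gamma$, then $\ell(w)$ is a multiple of $\ell(\gamma)$. Hence at most $CT$ loops with $\ell(w)\le T$ code iterates of $\gamma$. The iterate coded by $w$ has monodromy $\psi(w)$, which proves (c).

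Choose $g,t,x$ such that $g\phi^t\tilde\pi(x)$ projects into $W$. This remains true for all $x'$ sharing a long central word with $x$. By (3), extend that word to a loop $w_*$ with label $e$, in which the part preceding the position of $x_0$ has label $g$. Whenever $\psi(w)\in H$, the loop $w_*w$ codes a periodic orbit in $H\backslash X$ that meets $W$. With the preceding multiplicity bound, this proves "$\ge$" in (a).

*From orbits to loops.* Fix a small $\varepsilon>0$. By expansivity [BW] there is $\eta>0$ with the following property. If $y,y'\in M$ have periods $\tau,\tau'$ with $|\tau-\tau'|\le\eta$, and $d(\phi^ty,\phi^ty')\le\eta$ on $[0,\tau]$, then $y'=\phi^uy$ for some $|u|\le\varepsilon$.

Fix $k$ so large that agreement of $x,x'$ on $[-k,n+k]$ implies $d(\phi^t\pi x,\phi^t\pi x')\le\eta$ on $[0,r^{n+1}(x)]$. This is possible uniformly in $n$, because $\pi$ is continuous and $r$ is Hölder.

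Let $F\subset G$ be finite. Consider triples $(g,x,\tau)$ with $g\in F$, $\tau>0$ and
$$\phi^\tau g\tilde\pi(x)=hg\tilde\pi(x)\quad\text{for some }h\in H.$$
Define $n$ by $r^n(x)\le\tau<r^{n+1}(x)$. By compactness and proper discontinuity, $h=g\,\psi(x_0\dots x_n)\,b\,g^{-1}$ with $b$ in a fixed finite set. By (3), we can add a prefix and a suffix of bounded length to $x_{-k}\dots x_{n+k}$ to obtain $w\in\mathcal W$ with $\psi(w)=h$ and $|\ell(w)-\tau|\le C$.

Given $w$, there are boundedly many possibilities for $g$, for the word $x_{-k}\dots x_{n+k}$, and for $\lfloor\tau/\eta\rfloor$. If two triples share these data, then $\pi(x')=\phi^u\pi(x)$ with $|u|\le\varepsilon$. Also $\tilde\pi(x')=\phi^u\tilde\pi(x)$, since these are nearby lifts of one point.

For a suitable $F$, every periodic orbit meeting $W$ is represented by a triple. This proves "$\le$" in (a). For (b), take $F=\{e\}$ and choose on each $\gamma$ at least $c\ell(\gamma)$ points of $\pi(\Sigma)$, no two within flow time $\varepsilon$. Each loop arises from boundedly many of the chosen points. ∎

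## 3. Regeneration

The weights $e^{-s\ell(w)}$ are multiplicative only up to a constant. The next lemma replaces them by sums of exact products. It is a form of the regenerative representation of Gibbs states [La].

**Lemma 2.** *For each $s\in\mathbb R$ there are $q:\mathcal W\to(0,\infty)$ and $\theta\in(0,1)$ such that*
$$\omega(w):=\sum_{k\ge1}\ \sum_{w=w_1\cdots w_k}q(w_1)\cdots q(w_k)\asymp e^{-s\ell(w)},\qquad q(w)\le C\theta^{m(w)}e^{-s\ell(w)}.$$

*Proof.* By Sinai's lemma [PP, Proposition 1.2], $-sr$ has the same periodic sums as a Hölder function $f$ on the one-sided shift. Choose $\vartheta<1$ such that $f$ is Lipschitz for the metric $\vartheta^{\min\{i:x_i\ne y_i\}}$. On functions on the cylinder $[a]$, define
$$L_wu(x)=e^{f^{|w|}(wx)}u(wx).$$
Then $L_{ww'}=L_{w'}L_w$. Fix $o\in[a]$. Bounded distortion gives $L_w1(o)\asymp e^{-s\ell(w)}$.

Let $\mathcal C_b$ be the set of positive functions whose logarithm is $b$-Lipschitz. There is $b_0$ with $L_w\mathcal C_b\subset\mathcal C_{b_0+\vartheta b}$ for all $w$ and $b$. Choose $b$ with $b':=b_0+\vartheta b<b$, and put $Eu=u-\varepsilon u(o)$. For $u\in\mathcal C_{b'}$,
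$$(1-\varepsilon e^{b'})u\le Eu\le\theta u,\qquad\theta:=1-\varepsilon e^{-b'}.$$
For small $\varepsilon>0$, the Lipschitz constant of $\log Eu$ is at most $b'/(1-\varepsilon e^{b'})\le b$. Thus $E\mathcal C_{b'}\subset\mathcal C_b$.

Write $w=v_1\cdots v_m$ as a product of first-return loops, and set
$$q(w)=\varepsilon\,(L_{v_m}EL_{v_{m-1}}\cdots EL_{v_1}1)(o).$$
By induction, $0<q(w)\le\varepsilon\theta^{m-1}L_w1(o)$. Now insert the identity $u=Eu+\varepsilon u(o)1$ between consecutive factors of $L_{v_m}\cdots L_{v_1}$ and expand. The result is $\varepsilon L_w1(o)=\omega(w)$. ∎

## 4. Proof of Theorem A

Apply Lemma 2 with $s=h(X)\ge0$. Put $q(g)=\sum_{\psi(w)=g}q(w)$, which lies in $(0,\infty]$ by (3). Call a subgroup $H$ *neutral* if $q^{*k}(H)\le1$ for all $k\ge1$.

**Lemma 3.** (a) *$H$ is neutral if and only if $h(H\backslash X)=h(X)$.*

(b) *For some choice of the symbol $a$,*
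$$\sup_kq^{*k}(e)^{1/k}=1.\tag{5}$$

*Proof.* (a) Lemma 1 gives $h(H\backslash X)\ge s$. A loop with $\ell(w)\le T$ has at most $CT$ factors. So if $H$ is neutral, the sum of $\omega(w)$ over such loops with $\psi(w)\in H$ is at most $CT$. Hence $Z_H(T)\le CTe^{sT}$.

Conversely, suppose $q^{*k}(H)>1$. This inequality persists when $q(w)$ is replaced by $q(w)e^{-\delta|w|}$, for some $\delta>0$. Taking powers gives $\sum_{\psi(w)\in H}\omega(w)e^{-\delta|w|}=\infty$. By (4), $h(H\backslash X)>s$.

(b) By (a), the supremum is at most $1$. Suppose it is less than $1$ for every $a$. Choose $z>1$ with $\sum_kz^kq^{*k}(e)<\infty$ for every $a$.

Give each factorization of $w$ the probability $\prod q(w_i)/\omega(w)$. The probability of a cut at a prescribed place $w=w'w''$ is $\omega(w')\omega(w'')/\omega(w)$, which is at least $c$ by (4). So the expected number of factors is at least $c\,m(w)$. Jensen's inequality gives
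$$\sum_{w\in\mathcal W_a,\ \psi(w)=e}z^{c\,m(w)}\omega(w)\le\sum_kz^kq^{*k}(e)<\infty.$$
Every loop of length $n$ has a cyclic rotation based at a symbol that it visits at least $n/|\mathcal A|$ times. Rotation is at most $n$-to-one, and it preserves $\ell$ and triviality of the label. Hence $\sum_{\psi(w)=e}e^{\delta|w|-s\ell(w)}<\infty$ for some $\delta>0$. This contradicts $s=h(X)$. ∎

Fix such an $a$. Each $q(g)$ is finite, because $q(g)q(g^{-1})\le q^{*2}(e)\le1$. Put
$$Qu(x)=\sum_gq(g)u(xg),\qquad\mathcal S=\{u:G\to(0,\infty)\ :\ Qu\le u,\ u(e)=1\}.$$
Every $u\in\mathcal S$ satisfies the Harnack inequality
$$q(g^{-1})\le u(xg)/u(x)\le1/q(g).\tag{6}$$
By (6) and Fatou's lemma, $\mathcal S$ is compact under pointwise convergence.

**Lemma 4.** *$H$ is neutral if and only if $\mathcal S$ contains a left $H$-invariant function.*

*Proof.* If $u$ is such a function, then $q^{*k}(H)\le Q^ku(e)\le1$. Conversely, let $H$ be neutral. For $0<t<1$ put $u_t=\sum_{k\ge0}t^kQ^k1_H$. This function is left $H$-invariant, $1\le u_t(e)<\infty$, and $tQu_t\le u_t$. So it is positive and finite, and it satisfies (6) with $tq$ in place of $q$. Take a limit point of $u_t/u_t(e)$ as $t\uparrow1$. ∎

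In particular, $\mathcal S$ is non-empty.

**Lemma 5.** *Let $H$ be amenable, and let $N\le H$ be a neutral normal subgroup of $G$. There is a homomorphism $\chi:H\to\mathbb R$ whose kernel is neutral and contains $N$. In particular, $[H,H]$ is neutral.*

*Proof.* This is Roblin's argument [Ro]. Take an $N$-invariant $u\in\mathcal S$ and a right-invariant mean $\mathfrak m$ on $H$. By (6) we may define
$$\log\bar u(x)=\mathfrak m\big[h\mapsto\log(u(hx)/u(h))\big].$$
Jensen's inequality gives $\bar u(xg)/\bar u(x)\le\mathfrak m[h\mapsto u(hxg)/u(hx)]$. Multiplying by $q(g)$ and summing over arbitrary finite sets of $g$ shows that $\bar u\in\mathcal S$.

Invariance of the mean gives $\bar u(hx)=\bar u(h)\bar u(x)$ for $h\in H$. So $\chi=\log\bar u|_H$ is a homomorphism and $\bar u$ is $\ker\chi$-invariant. For $n\in N$, normality gives $u(hn)=u(h)$, so $\chi(n)=0$. For the last assertion take $N=\{e\}$. ∎

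**Lemma 6.** *Suppose that every conjugate of $H$ contains one of finitely many non-amenable subgroups $L_1,\dots,L_j$. Then $H$ is not neutral.*

*Proof.* We may assume that $L_i$ has a finite generating set $F_i$. Put $F=\bigcup F_i$, and suppose $H$ is neutral. Apply Lemma 4 to $q$ and to $g\mapsto q(g^{-1})$. This gives positive left $H$-invariant functions $u,v$ with $Qu\le u$ and $\sum_xv(x)q(x^{-1}y)\le v(y)$. Put
$$m=uv,\qquad P(x,y)=q(x^{-1}y)u(y)/u(x).$$
Then $\sum_yP(x,y)\le1$ and $\sum_xm(x)P(x,y)\le m(y)$. By (6), $P(x,xg)\ge q(g)q(g^{-1})$. So for finitely supported real $f$,
$$\langle f-Pf,f\rangle_m\ge\tfrac12\sum_{x,y}m(x)P(x,y)(f(x)-f(y))^2\ge c\sum_x\sum_{g\in F}m(x)(f(x)-f(xg))^2.$$

If $L_i\le x^{-1}Hx$, then $Hx$ is a union of left cosets of $L_i$, and $m$ is constant on $Hx$. On each such left coset, non-amenability gives
$$\sum_y\sum_{g\in F_i}(f(y)-f(yg))^2\ge c\sum_yf(y)^2.$$
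Therefore $\langle Pf,f\rangle_m\le(1-\delta)\|f\|_m^2$ for some $\delta>0$.

For finite $\Omega\ni e$, the Perron eigenvalue of $P|_\Omega$ is thus at most $1-\delta$. Hence $(P|_\Omega)^k(e,e)\le(1-\delta)^k$. Letting $\Omega\uparrow G$ gives $q^{*k}(e)\le(1-\delta)^k$, contrary to (5). ∎

**Lemma 7.** *If $N_1$ and $N_2$ are normal and neutral, then $N_1N_2$ is neutral.*

*Proof.* Take $N_i$-invariant functions $u_i\in\mathcal S$, and put $u_i^x(g)=u_i(xg)/u_i(x)$. Each $u_i^x$ lies in $\mathcal S$, and it is $N_i$-invariant by normality. For $u=\sqrt{u_1u_2}$ we have
$$\frac{Qu(x)}{u(x)}\le1-\delta(x),\qquad\delta(x)=\frac12\sum_gq(g)\Big(\sqrt{u_1^x(g)}-\sqrt{u_2^x(g)}\Big)^2.$$
Thus $q^{*k}(e)\le(1-\inf\delta)^k$, and (5) forces $\inf\delta=0$. Choose $x_n$ with $\delta(x_n)\to0$. Along a subsequence, $u_1^{x_n}$ and $u_2^{x_n}$ converge to the same element of $\mathcal S$. It is invariant under both $N_1$ and $N_2$. ∎

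**Proof of Theorem A.** By Lemma 3, each assertion is a statement about neutral subgroups.

*Part 1.* If $N$ is amenable, use Lemma 5. Otherwise $N$ contains a finitely generated non-amenable subgroup $L$. Containing $L$ is an open condition on subgroups. By minimality and compactness, every conjugate of $N$ contains one of finitely many conjugates $L_i$ of $L$. So every conjugate of $[N,N]$ contains one of the non-amenable groups $[L_i,L_i]$, and Lemma 6 applies.

*Part 2.* By Lemma 7, the neutral normal subgroups form a directed family. Their union $K$ is neutral by monotone convergence, and so is every subgroup of $K$. Lemmas 5 and 6 give $[R,R]\le K\le R$. Apply Lemma 5 to $K\le R$ to obtain $\chi$. The preimage in $R$ of the torsion subgroup of $R/K$ is normal in $G$ and lies in $\ker\chi$. It is therefore neutral, so it equals $K$.

*Part 3.* Suppose every subgroup in the closure is non-amenable. Each then contains a finitely generated non-amenable subgroup. By compactness finitely many of these suffice, and Lemma 6 applies. ∎

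**Proof of the Corollary.** Let $V$ be the manifold, and consider the geodesic flow on the unit tangent bundle $X$ of $N_1\backslash\widetilde V$. It is transitive because $N_1$ has full limit set [Eb]. By [PPS, Chapter 4], $h(X)$ and $h((N_2/N_1)\backslash X)$ are the critical exponents of $N_1$ and $N_2$. If they are equal, part 2 shows that $N_2/N_1$ is amenable. The converse is Roblin's theorem [Ro]: in negative curvature, a non-elementary normal subgroup of a discrete group has the same critical exponent if the quotient is amenable. ∎

**Remark.** With $r\equiv1$, the same proof gives Theorem A for transitive group extensions of subshifts of finite type. In that setting, $[N,N]$ cannot be replaced by $[G,N]$.

Indeed, let $\mathbb F$ be free on $a,b$, and put $N=\mathbb Z[\mathbb F]$ and $G=N\rtimes\mathbb F$. Label the full $26$-shift by $a^{\pm1}$, $b^{\pm1}$, $\pm1\in N$, and twenty copies of
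$$\beta=2(1+a)-(1+b+b^2+b^3)\in[G,N].$$
The $G/[G,N]$-extension has entropy at least $\log20$. Let $\chi(f)$ be the sum of the coefficients of $f\in N$ over reduced words ending in $a^{\pm1}$. Then $\chi(x\beta)\ge1$ for all $x\in\mathbb F$. So the sum of $u(f,x)=2^{-\chi(f)}$ over the $26$ successors of a point is at most $4+\frac52+10$ times its value at that point. The $G$-extension therefore has entropy less than $\log17$, although $N$ is abelian.

## 5. Centred random walks

A probability measure on $G$ with finite first moment is *centred* if every homomorphism $G\to\mathbb R$ has mean zero. Moments refer to the word length $|\cdot|$ for $S$.

**Proposition 8.** *Let $(g_t)$ be a rate-one continuous-time random walk on $G$ started at $e$. Suppose its jump law is centred, has full support, and has an exponential moment. Put $D(t)=\mathbb P(g_t=e)$ and $U(t)=\sup_g\mathbb P(g_t=g)$. Then for $t\ge1$:*

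(a) *$U(t)\le Cp(ct)$.*

(b) *If $G$ is amenable, then $D(t)\ge c\,p(t)^C$.*

(c) *If $G$ is virtually nilpotent with growth degree $d$, then $D(t)\asymp U(t)\asymp t^{-d/2}$.*

For finitely supported jumps, (c) is due to Alexopoulos [Al]. Our lower bounds adapt Nash's method [Na]. The use of relations to exploit centring is related to the cycle decompositions in [Ma].

Let $\nu$ be the law of $g_1$. It has the same three properties as the jump law. In this section $Qu(x)=\sum_g\nu(g)u(xg)$.

### 5.1. Proof of (a)

Put $\check\nu(g)=\nu(g^{-1})$. Hölder's inequality for the trace $\tau(A)=\langle A\delta_e,\delta_e\rangle$ on the group von Neumann algebra [FK] gives, for every $g$,
$$\nu^{*4n}(g)\le\tau(|Q|^{4n})=(\check\nu*\nu)^{*2n}(e).$$
Pittet and Saloff-Coste [PS] proved that every symmetric probability $\zeta$ with generating support and finite second moment satisfies $\zeta^{*2n}(e)\le Cp(cn)$. Apply this to $\zeta=\check\nu*\nu$, and use that $U$ is non-increasing. ∎

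### 5.2. A logarithmic inequality

Write
$$\nabla_gv(x)=v(xg)-v(x),\qquad|\nabla v|^2=\sum_{b\in S}|\nabla_bv|^2,\qquad\mathcal E(f)=\sum_x|\nabla f|^2(x).$$
Then $\|\nabla_gf\|_2\le|g|\,\mathcal E(f)^{1/2}$.

**Lemma 9.** *Let $\zeta$ be centred with finite third moment. Suppose $B:G\to\mathbb R$ satisfies*
$$|B(gb)-B(g)-B(b)|\le\delta(1+|g|)^2\qquad(g\in G,\ b\in S).$$
*Then $|\sum_g\zeta(g)B(g)|\le C\delta$, with $C$ independent of $B$ and $\delta$.*

*Proof.* We have $|B(e)|\le\delta$ and
$$\Big|B(b_1\cdots b_n)-\sum_iB(b_i)\Big|\le\delta n^3.\tag{7}$$
Let $\mathcal R\subset\mathbb R^S$ be spanned by the letter-count vectors of words representing $e$. Since $S$ is symmetric, $\mathcal R^\perp$ consists exactly of the restrictions to $S$ of homomorphisms $G\to\mathbb R$.

Let $\mathbf n(g)$ be the letter-count vector of a shortest non-empty word for $g$, and put $\mathbf n=\sum\zeta(g)\mathbf n(g)$. By (7), $\sum\zeta(g)B(g)=\langle\mathbf n,B|_S\rangle+O(\delta)$. Centring says that $\mathbf n\in\mathcal R$. So $\mathbf n$ is a fixed finite linear combination of count vectors of relations. By (7), each of these pairs with $B|_S$ to give $O(\delta)$. ∎

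Call $u:G\to(0,\infty)$ *admissible* if $Qu\le2u$. Then $v=\log u$ satisfies $|\nabla v|\le C$, uniformly in $u$. Let $\rho=f^2$, with $f\ge0$, be a probability with finite first moment. Write $\rho(v)=\sum_x\rho(x)v(x)$, and put $V=\rho(|\nabla v|^2)$.

For $B(g)=\rho(\nabla_gv)$ we have
$$B(gb)-B(g)-B(b)=\sum_y\big(\rho(yg^{-1})-\rho(y)\big)\nabla_bv(y).$$
Use Cauchy–Schwarz and the inequality
$$|\alpha^2-\beta^2|\le2\beta|\alpha-\beta|+|\alpha-\beta|^2\qquad(\alpha,\beta\ge0).\tag{8}$$
They bound the last sum in absolute value by $2|g|\sqrt{\mathcal E(f)V}+C|g|^2\mathcal E(f)$. Lemma 9 then gives, for $\zeta\in\{\nu,\mu\}$,
$$\Big|\sum_g\zeta(g)\rho(\nabla_gv)\Big|\le C\big(\sqrt{\mathcal E(f)V}+\mathcal E(f)\big).\tag{9}$$

Next fix $x$, and put $z_g=\nabla_gv(x)$ and $\bar z=\sum\nu(g)z_g$. The numbers $\bar z$ and $z_b$, for $b\in S$, are uniformly bounded, and $z_e=0$. The function $e^z-1-z$ is non-negative, and is at least $cz^2$ on bounded sets. Therefore
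$$\frac{Qu(x)}{u(x)}\ge e^{\bar z}\Big(1+c\sum_{b\in S}(z_b-\bar z)^2\Big)\ge\exp\big(\bar z+c'|\nabla v|^2(x)\big).$$
Take logarithms, average over $\rho$, and apply (9). We obtain
$$\rho(\log Qu)\ge\rho(\log u)+cV-C\mathcal E(f),\tag{10}$$
with constants independent of $u$ and $\rho$.

We shall apply (10) to the admissible functions
$$u_m(x)=\sum_{j\ge0}2^{-j-1}\nu^{*(m+j)}(x^{-1}),$$
which satisfy $Qu_m=u_{m+1}$.

To remove the averaging over $j$, compare the Poisson weights of means $t+j$ and $t$. At any integer $k\le3t/2$, their ratio is $e^{-j}(1+j/t)^k\le e^{j/2}$. Hence
$$D(t+j)\le e^{j/2}D(t)+\mathbb P\big(\mathrm{Poisson}(t+j)>3t/2\big).$$
Since $e^{1/2}<2$, it follows that
$$\sum_{j\ge0}(j+1)2^{-j}D(t+j)\le CD(t)+Ce^{-ct}.\tag{11}$$
Also $D(t+t')\ge e^{-t'}D(t)$. So it suffices to prove the lower bounds for large $t\in4\mathbb N$.

### 5.3. Proof of (b)

We test (10) against a bridge of the simple random walk. Let $n$ be even, and let $X_0,\dots,X_n$ be the $\mu$-walk from $e$ conditioned on $X_n=e$. Let $\rho_j=f_j^2$ be the law of $X_j$, and put $\pi_j(x,b)=\mathbb P(X_j=x,\,X_{j+1}=xb)$. Define
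$$\eta_j=\sum_{x,b}\Big[\big(\sqrt{\pi_j(x,b)}-f_j(x)\sqrt{\mu(b)}\big)^2+\big(\sqrt{\pi_j(x,b)}-f_{j+1}(xb)\sqrt{\mu(b)}\big)^2\Big].$$

The bridge is a Markov chain. Its relative entropy with respect to the unconditioned walk is $-\log\mu^{*n}(e)$. By the chain rule, this is the sum over $j$ of the relative entropies of $\pi_j$ with respect to $\rho_j\otimes\mu$. The relative entropy of probability vectors $\alpha,\beta$ is at least $\sum(\sqrt\alpha-\sqrt\beta)^2$. This bounds the first terms of the $\eta_j$, and time reversal bounds the second. Thus
$$\sum_{j<n}\eta_j\le-2\log\mu^{*n}(e).\tag{12}$$

For each $b\in S$, including $b=e$, we have $\|f_j-f_{j+1}(\cdot\,b)\|_2^2\le2|S|\eta_j$. Hence $\mathcal E(f_j)\le C\eta_j$.

Let $u$ be admissible, $v=\log u$ and $V=\rho_j(|\nabla v|^2)$. By (8) and (9),
$$\rho_{j+1}(v)-\rho_j(v)=\sum_{x,b}\big(\pi_j(x,b)-\rho_j(x)\mu(b)\big)\nabla_bv(x)+\sum_b\mu(b)\rho_j(\nabla_bv)\le C\big(\sqrt{\eta_jV}+\eta_j\big).$$
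Combining this with (10) gives
$$\rho_j(\log Qu)\ge\rho_{j+1}(\log u)-C\eta_j.$$
Take $u=u_{n-j-1}$ and sum over $j$. Since $\rho_0=\rho_n=\delta_e$ and $u_0(e)\ge\frac12$, (12) yields $u_n(e)\ge\frac12\mu^{*n}(e)^C$. For amenable $G$ this decays subexponentially, so (11) proves (b). ∎

### 5.4. Proof of (c)

Balls of radius $L\ge1$ have size $\asymp L^d$, and $p(t)\asymp t^{-d/2}$ [Wo, §§14–15]. So (a) gives the upper bound. For the lower bound, let $n$ be large and put $L=\lceil A\sqrt n\rceil$, where $A$ is a large constant. Let $B=\{x:|x|\le L\}$.

*Step 1: $\nu^{*m}(B)\ge\frac12$ for $m\le2n$.* Let $z,f\in\ell^2(G)$. For the function $g\mapsto\langle\nabla_gz,f\rangle$, the difference bounded in Lemma 9 equals $\langle\nabla_bz,\nabla_{g^{-1}}f\rangle$. Hence
$$|\langle z-Qz,f\rangle|\le C\sqrt{\mathcal E(z)\mathcal E(f)}.$$
Also $\|z\|_2^2-\|Qz\|_2^2=\sum_x\mathrm{Var}_{g\sim\nu}\,z(xg)\ge c\,\mathcal E(z)$.

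Let $f$ be the unit vector proportional to $(1-2|x|/L)_+$, so that $\mathcal E(f)\le C/L^2$. Then
$$1-\langle Q^mf,f\rangle\le C\sum_{i<m}\sqrt{\mathcal E(Q^if)\mathcal E(f)}\le C\sqrt{m\mathcal E(f)}\le C/A.$$
Since $\langle Q^mf,f\rangle\le\nu^{*m}(B)$, the claim follows for large $A$, which we now fix.

*Step 2: a weighted Poincaré inequality.* Let $\rho$ be the probability proportional to $e^{-|x|/L}$. Then $\mathcal E(\sqrt\rho)\le C/n$. Also $\rho\le Cn^{-d/2}$ everywhere, and $\rho\ge cn^{-d/2}$ on $B$. We claim that every Lipschitz function $v$ satisfies
$$\rho(|v-\rho(v)|)\le CL\,\rho(|\nabla v|).\tag{13}$$

Put $\delta(z)=|B|^{-1}\sum_{|g|\le3L}|\nabla_gv(z)|$. The weight $\rho$ changes by a bounded factor over distance $3L$, so $\rho(\delta)\le CL\rho(|\nabla v|)$.

Given $x$, choose points $e=x_0,\dots,x_k=x$ along a geodesic, spaced $L$ apart except for a possibly shorter last step. Let $v_B$ be the average of $v$ on $B$. Comparing the averages of $v$ on consecutive balls $x_iB$ gives
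$$|v(x)-v_B|\le\delta(x)+|B|^{-1}\sum_{i<k}\sum_{z\in x_iB}\delta(z).$$
Each $z$ occurs at most three times. If it occurs, then $|x|\ge|z|+|z^{-1}x|-2L$, so $\rho(x)\le e^2\rho(z)e^{-|z^{-1}x|/L}$. Since $\sum_ge^{-|g|/L}\le C|B|$, summing over $x$ gives $\rho(|v-v_B|)\le C\rho(\delta)$. This proves (13).

*Step 3: Nash's argument.* For $n\le m\le2n$, put $v_m=\log(n^{d/2}u_m)$ and $y_m=-\rho(v_m)$. By (a), $u_m\le Cn^{-d/2}$. By Step 1, $\sum_Bu_m\ge\frac14$. So $u_m\ge1/(8|B|)$ on at least $cn^{d/2}$ points of $B$, and thus $v_m\ge-C$ on a set of $\rho$-measure at least $c$.

By (13) and Cauchy–Schwarz, $(y_m-C)_+^2\le Cn\,\rho(|\nabla v_m|^2)$. Now (10) gives, for a suitable constant $C_1$,
$$y_{m+1}\le y_m+C/n\quad\text{always},\qquad y_{m+1}\le y_m-cy_m^2/n\quad\text{if }y_m\ge C_1.$$
If some $y_m$ is less than $C_1$, the first inequality bounds $y_{2n}$ above. Otherwise $1/y_{m+1}\ge1/y_m+c/n$ throughout, so $y_{2n}\le1/c$. In both cases $y_{2n}\le C$.

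Since $\rho(x)=\rho(x^{-1})$, Jensen's inequality gives
$$\sum_{j\ge0}(j+1)2^{-j-2}D(4n+j)=\sum_xu_{2n}(x)u_{2n}(x^{-1})\ge\frac{n^{-d}e^{-2y_{2n}}}{\max\rho}\ge cn^{-d/2}.$$
Apply (11). ∎

## 6. Proof of Theorem B

### 6.1. The centred walk attached to the flow

Let $P$ denote topological pressure on $\Sigma$. We use two standard facts about a Hölder function $f$ [PP]:

- The series $\sum_{w\in\mathcal W}\exp f^{|w|}(w^\infty)$ converges if $P(f)<0$ and diverges if $P(f)>0$.
- $P(f-\delta1_{[a]})<P(f)$ for $\delta>0$, because equilibrium states have full support.

For $\chi\in\mathrm{Hom}(G,\mathbb R)$, define $\beta(\chi)$ by $P(-\beta(\chi)r+\chi\circ\psi)=0$. The function $\beta$ is continuous. By the variational principle, $\beta(\chi)\ge\chi(\psi(w))/\ell(w)$ for every loop $w$. So by (3), $\beta(\chi)\to\infty$ as $\chi\to\infty$. Let $s=\beta(\chi_0)$ be its minimum. Then $P(-sr+\chi\circ\psi)\ge0$ for all $\chi$, with equality at $\chi_0$.

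Take $q$ from Lemma 2 for this $s$, and set
$$F(\chi,t)=\sum_wq(w)e^{\chi(\psi(w))+t|w|}.$$
The bound $q(w)\le C\theta^{m(w)}e^{-s\ell(w)}$ and the two facts above show that $F$ is finite, hence smooth, near $(\chi_0,0)$. Moreover,
$$\sum_{k\ge1}F(\chi,t)^k\asymp\sum_we^{-s\ell(w)+\chi(\psi(w))+t|w|}.$$
Thus $F(\chi_0,t)<1$ for $t<0$, while $F(\chi,t)\ge1$ for all $\chi$ and all $t>0$. It follows that $F(\chi_0,0)=1$ and that $F(\cdot,0)$ has a local minimum at $\chi_0$. Therefore
$$\tilde q(w)=q(w)e^{\chi_0(\psi(w))}$$
is a probability on $\mathcal W$ under which $|w|$ has an exponential moment. Its image in $G$ has full support. The image is centred because the derivative of $F(\cdot,0)$ vanishes at $\chi_0$.

Let independent loops with law $\tilde q$, called *blocks*, arrive at the times of a rate-one Poisson process. Let $W_t$ be their concatenation up to time $t$. Put $g_t=\psi(W_t)$ and $\ell_t=\ell(W_t)$, where the empty word has label $e$ and length $0$. Proposition 8 applies to $(g_t)$.

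If $\chi_0(\psi(w))=0$, then $\omega(w)=\int_0^\infty\mathbb P(W_t=w)\,dt$. Hence, uniformly over intervals $J\subset(0,\infty)$,
$$\sum_{\psi(w)=e,\ \ell(w)\in J}e^{-s\ell(w)}\asymp\mathcal G(J):=\int_0^\infty\mathbb P(g_t=e,\ \ell_t\in J)\,dt.\tag{14}$$

A loop with $\ell(w)\le T$ has at most $CT$ blocks. So the sum of $e^{-s\ell(w)}$ over such loops with label in $\ker\chi_0$ is at most $CT$. On the other hand, $Z$ grows exponentially: by (3) there are two loops with label $e$ that begin with different first-return loops, and they generate a free semigroup. Consequently
$$s>0,\qquad Z_{\ker\chi_0}(T)\le CTe^{sT}.\tag{15}$$
We prove the estimates with $s$ in place of $h(X^{\rm ab})$, and identify $s$ at the end.

### 6.2. The distribution of the period

By (4), $t\mapsto\mathbb E\ell_t$ is locally bounded and additive up to $C_0$. So $|\mathbb E\ell_t-\kappa t|\le C_0$ for some $\kappa$, and $\kappa>0$ because $\ell(w)\ge c|w|$.

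Reveal the blocks one unit time interval at a time. If $\xi_i$ is the word arriving in the $i$th interval, (4) bounds the $i$th martingale difference of $\ell_t$ in absolute value by $4C_0+\ell(\xi_i)+\mathbb E\ell(\xi_i)$. These bounds are independent of the past and have a uniform exponential moment. Thus $\mathbb Ee^{z(\ell_t-\mathbb E\ell_t)}\le e^{Cz^2(1+t)}$ for small $|z|$, and
$$\mathbb P(|\ell_t-\kappa t|\ge y)\le C\exp\big(-cy^2/(1+t+y)\big).\tag{16}$$

Fix a loop $\alpha$ with $\psi(\alpha)=e$ and $\ell(\alpha)\ge3C_0+1$. By (4), inserting $\alpha$ anywhere in a sequence of blocks increases $\ell$ by an amount in $[1,C_2]$, for a constant $C_2$.

The blocks equal to $\alpha$ form a Poisson process of rate $\lambda=\tilde q(\alpha)$, independent of the other blocks. On $[0,t]$, realize their arrival times as the first $N$ terms of an independent uniform sequence, where $N$ is an independent Poisson variable of mean $\lambda t$. Let $\mathcal F$ be generated by that sequence and by the process of the other blocks. Then:

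> $(*)$ $N$ is independent of $\mathcal F$, and $g_t$ is $\mathcal F$-measurable. Moreover $\ell_t=\Lambda(N)$, where $\Lambda$ is an $\mathcal F$-measurable function with $1\le\Lambda(j+1)-\Lambda(j)\le C_2$.

In particular, for any $g$ and any interval $J$ of bounded length,
$$\mathbb P(g_t=g,\ \ell_t\in J)\le Ct^{-1/2}U(t).\tag{17}$$

Split $W_t$ into two independent copies of $W_{t/2}$. If $|\ell_t-\kappa t|\ge y$, the period of one half differs from $\kappa t/2$ by at least $(y-C_0)/2$. Apply (16) to that half and condition on it. The event $g_t=e$ then prescribes the label of the other half. For $t\ge1$ this gives
$$\mathbb P(g_t=e,\ |\ell_t-\kappa t|\ge y)\le CU(t/2)\,e^{-cy^2/(t+y)}.\tag{18}$$
Using (17) for the other half gives, with $y=|T-\kappa t|$,
$$\mathbb P(g_t=e,\ |\ell_t-T|\le1)\le Ct^{-1/2}U(t/2)\,e^{-cy^2/(t+y)}.\tag{19}$$

### 6.3. The upper bound

In (14), use (16) for $t\le T/(2\kappa)$ and (19) for larger $t$. By Proposition 8(a) and (2),
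$$\mathcal G([T-1,T])\le Ce^{-cT}+CU(T/(4\kappa))\le Cp(c'T).$$
Sum over unit intervals covering $[T/2,T]$, and use (15) for shorter loops. This gives
$$Z(T)\le Ce^{sT}p(cT).\tag{20}$$

By Lemma 1(b), the prime orbits with period in $(T/2,T]$ contribute at most $CZ(T+C)/T$ to $\Pi(T)$. Every other orbit counted by $\Pi(T)$ is an iterate, possibly the first, of a prime orbit of period at most $T/2$ whose monodromy has finite order. Such monodromy lies in $\ker\chi_0$. By Lemma 1(b) and (15), these orbits number
$$O(T^2e^{sT/2}).\tag{21}$$
After decreasing $c$ and using (2), we obtain $\Pi(T)\le Ce^{sT}p(cT)/T$.

### 6.4. The lower bound

If $G$ is non-amenable, then $p$ decays exponentially. For large $C$, the lower bound then follows from $\Pi(T)\ge1$, which holds for large $T$ by (3) and Lemma 1(c).

Let $G$ be amenable and $T$ large. Put
$$I=[T/\kappa-\sqrt T,\ T/\kappa],\qquad D_*=\inf_{t\in I}D(t),\qquad U_*=U(T/(4\kappa)),$$
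so that $D_*\le U_*\le1$. For a large constant $A$, set
$$y=A\sqrt{T\,\big(1+\log(U_*/D_*)\big)}.$$
By Proposition 8(b) and amenability, $y=o(T)$.

Fix $t\in I$. If $A$ is large enough, then $|\kappa t-T|\le y$, and (18) and Chebyshev's inequality give
$$\mathbb P(g_t=e,\ |\ell_t-\kappa t|\ge y)\le D_*/4,\qquad\mathbb P(|N-\lambda t|>y)\le1/4.$$
Since $N$ is independent of $g_t$,
$$\mathbb P\big(g_t=e,\ |\Lambda(N)-T|\le2y,\ |N-\lambda t|\le y\big)\ge D_*/2.$$

On this event, $(*)$ and $y=o(T)$ provide an integer $j\ge0$ with $|j-N|\le2y+1$ and $\Lambda(j)\in[T-C_2,T]$. So the $\mathcal F$-measurable event
$$\big\{g_t=e,\ \text{and }\Lambda(j)\in[T-C_2,T]\text{ for some }j\text{ with }|j-\lambda t|\le4y\big\}$$
has probability at least $D_*/2$. By Stirling's formula, every $j$ in this range satisfies
$$\mathbb P(N=j)\ge cT^{-1/2}e^{-Cy^2/T}\ge c'T^{-1/2}(D_*/U_*)^{C'}.$$
Condition on $\mathcal F$, integrate over $t\in I$, and apply (14). We get
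$$Z(T)\ge c\,e^{sT}D_*(D_*/U_*)^C.\tag{22}$$

By Proposition 8(b) and (2), the right side is at least $ce^{sT}p(T)^{C''}$. If $G$ is virtually nilpotent, Proposition 8(c) gives $D_*\asymp U_*\asymp T^{-d/2}$, so the right side is at least $ce^{sT}T^{-d/2}$. Lemma 1(c) converts these into the required lower bounds for $\Pi(T)$. In the virtually nilpotent case the upper bound matches, since $p(cT)\asymp T^{-d/2}$. By (21), non-prime orbits are negligible whenever $G$ is amenable.

### 6.5. Identification of $s$

The cover $X^{\rm ab}$ is coded by the same $\Sigma$ and $r$, with labels reduced modulo $[G,G]$. Its deck group has the same homomorphisms to $\mathbb R$ as $G$, so it yields the same number $s$. That deck group is amenable. Applying (20), (22) and Lemma 1(a) to $X^{\rm ab}$ gives $h(X^{\rm ab})=s$. This completes the proof of Theorem B. ∎
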